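\documentclass[10pt,letterpaper,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,mathtools,mathrsfs,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\1}{\mathbf 1}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\ee}{\mathrm e}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\OpW}{\operatorname{Op}^{\rm W}}
\newcommand{\OpA}{\operatorname{Op}^{\rm A}}
\newcommand{\gH}{\mathfrak H}
\newcommand{\HH}{\mathbb H}
\newcommand{\JJ}{\mathbb J}
\newcommand{\UU}{\mathbb U}
\newcommand{\TT}{\mathbb T}
\newcommand{\Lcal}{\mathcal L}
\newcommand{\Fs}{\mathscr F}
\newcommand{\gf}{\mathfrak g}
\newcommand{\pp}{\mathsf p}
\newcommand{\QQ}{\mathsf Q}
\newcommand{\HS}{\mathfrak S^2}
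\newcommand{\wick}[1]{{:}#1{:}}

\title[The dilute Bose gas and the cubic NLS in 2D]{Classical-field limit of the dilute Bose gas: The $\Phi^4_2$ measure and cubic NLS correlations in 2D}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive the $\Phi^4_2$ measure, and all time-dependent correlation functions of the Wick-ordered cubic NLS equation on $\TT^2$, from the Gibbs state and the Heisenberg dynamics of a dilute Bose gas. At inverse temperature $\lambda$, the range of the interaction may be any $o(\lambda^{1/2})$. This includes the Gross--Pitaevskii regime, where the range is exponentially small and the coupling constant is given by the scattering length. Earlier derivations of $\Phi^4_2$ required a range much larger than the interparticle distance, and the dynamical limit in 2D was known only for a fixed nonlocal interaction. The proof rests on one estimate for the quantum equation of motion, obtained in imaginary time, and on the essential skew-adjointness of the Liouville operator of the cubic NLS equation, which we also establish.
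\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Close to its transition, a Bose gas has many particles in each low-energy mode, and these modes are expected to behave like a classical field. In two dimensions, the descriptions to be compared are
\[
 \Gamma_\lambda=\mathcal Z_\lambda^{-1}\ee^{-\lambda\HH_\lambda},
 \qquad
 \dd\nu(u)=\mathfrak Z^{-1}\exp\Big(-\frac g2\int_{\TT^2}\wick{|u|^4}\Big)\dd\mu_0(u).
\]
The first is the grand-canonical state of bosons with a repulsive pair potential $\lambda v$ of range $\varepsilon$. The second is the $\Phi^4_2$ measure, built on the Gaussian free field $\mu_0$. In the physics literature, the critical region of the dilute 2D gas is analyzed by replacing the first with the second, the constant $g$ being determined by two-body scattering \cite{FH88,PRS01,PS02}.

The mathematical study of such limits began with Lewin--Nam--Rougerie \cite{LNR15}. For a fixed potential in 2D and 3D, the limit $\lambda\downarrow0$ is a nonlocal Hartree measure \cite{LNR21,FKSS22}. Fr\"ohlich--Knowles--Schlein--Sohinger \cite{FKSS25} obtained $\Phi^4_2$ by letting $\varepsilon\downarrow0$ more slowly than any power of $\lambda$; see \cite{CKRT26} for trapped gases. Power laws $\varepsilon=\lambda^\eta$ were reached for small $\eta$ in \cite{NZZ25,NYZ26}, for $\eta<1/24$ by Jougla--Rougerie \cite{JR26}, and for all $\eta<1/2$ by Liang \cite{L26}. The interparticle distance is of order $(\lambda/|\log\lambda|)^{1/2}$, so in all these works each particle interacts with many others at once. The dilute regime, in which $\varepsilon$ is much smaller than this distance, is posed as an open problem in \cite{JR26}. For dilute gases the leading interaction correction to the free energy is known \cite{DMS20,MS20}, but this precision does not resolve the fluctuations described by $\nu$.

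Less is known about the dynamics. Bourgain \cite{B96} constructed a $\nu$-preserving flow $S_t$ for the equation
\begin{equation}\label{eq:NLS}
 \ii\partial_tu=(-\Delta+m)u+g\,\wick{|u|^2u}\qquad\text{on }\TT^2.
\end{equation}
Time-dependent correlations of the 1D cubic equation were derived from quantum Gibbs states in \cite{FKSS19}. Recently, Nam--Zhu--Zhu \cite{NZZ26} treated the Hartree equation in 2D and 3D, for a fixed potential with $\sum_k\langle k\rangle|\widehat v(k)|<\infty$. We know of no such result for the local equation \eqref{eq:NLS}. The derivation of the 2D Gross--Pitaevskii equation in \cite{JLP19} concerns condensates with a regular wave function, whereas $\nu$-typical fields are not even functions.

It is thus natural to ask whether $\nu$ and $S_t$ really describe a thermal gas of particles that interact through rare and strong collisions.

We prove that they do. Suppose that $\varepsilon=o(\lambda^{1/2})$ and that the scattering length $a_\lambda$ of $\lambda v$ satisfies $\pi\lambda\log(1/a_\lambda)\to1/g$. With an explicit chemical potential, Theorem~\ref{thm:main} shows that the rescaled reduced density matrices converge to those of $\nu$ in the Hilbert--Schmidt norm, and that
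\[
 \Tr\Big(\prod_{j=1}^J\big(\ee^{\ii t_j\HH_\lambda}\OpW(P_j)\ee^{-\ii t_j\HH_\lambda}\big)\Gamma_\lambda\Big)
 \longrightarrow\int\prod_{j=1}^JP_j(S_{t_j}u)\,\dd\nu(u)
\]
for all times and all polynomials $P_j$ in finitely many modes. Every exponent $\eta>1/2$ is allowed. So is the potential $\varepsilon^{-2}W(x/\varepsilon)$ with $\varepsilon=\ee^{-1/(\pi g\lambda)}$, which after a change of units is a gas with a \emph{fixed} potential $W$ in a large box. On the classical side, Theorem~\ref{thm:core} shows that polynomials are a core for the generator of Bourgain's flow.

There are several obstacles. In a dilute gas the particles can avoid each other, so the potential energy has no pointwise lower bound that compensates the positive chemical potential. A variational comparison with uncorrelated trial states produces $\int v$ in place of $g$, and in the Gross--Pitaevskii regime this is wrong by a factor of order $\lambda^{-1}$. The norm of $L^2(\Gamma_\lambda)$, in which the generators converge in \cite{NZZ26}, is also too strong: already in the free state, the squared norm of the commutator of $\HH_\lambda$ with a scaled creation operator contains a term $\lambda^2\int v^2$, which diverges when $\varepsilon\ll\lambda$. Finally, the uniqueness proof in \cite{NZZ26} compares $C^1$ Hartree potentials, and these have no counterpart in \eqref{eq:NLS}.

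We keep from \cite{NZZ26} the general scheme of proving convergence of generators and then uniqueness in the limit, but each part requires a different argument. There are five steps.

\emph{Step 1: Pointwise bounds.}
Since $v\ge0$, correlation functions in imaginary time are nonnegative, and they increase when an interaction is removed. This monotonicity goes back to Ginibre \cite{G71}. We use it for a time of order $1/|\log\lambda|$, during which the chemical potential is harmless, and obtain bounds that lose only powers of $\log\lambda$. The particle number is controlled by a collision estimate for small groups of Brownian bridges.

\emph{Step 2: The quantum generator.}
We measure the quantum force in an average of the norms $\|\Gamma_\lambda^{s/2}X\Gamma_\lambda^{(1-s)/2}\|_{\HS}$, which underlie the Duhamel two-point function \cite{DLS78}. In these norms two colliding particles can be propagated for a short imaginary time by the two-body semigroup. This replaces $v$ by its product with the scattering solution. A Schwinger--Dyson identity then removes the high modes, and what remains is the classical force.

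\emph{Step 3: Equilibrium.}
Step 2 and the KMS condition imply that the lower symbol of $\Gamma_\lambda$ nearly satisfies the integration by parts formula of a truncated $\Phi^4_2$ measure. That the exact formula characterizes Gibbs measures is known; see \cite{AS23}. We prove a uniform Poincar\'e inequality, which makes this characterization quantitative. No variational principle is used.

\emph{Step 4: Uniqueness.}
Bourgain's estimates control the linearized Galerkin flow in $H^\kappa$ for a small $\kappa>0$. Since the flow is symplectic, they also control it in $H^{-\kappa}$, and in this space the Galerkin error tends to zero. A cutoff at all dyadic scales converts this observation into the core property.

\emph{Step 5: Correlations.}
The Gibbs state is asymptotically a trace on the algebra of time-evolved modes. This yields uniform bounds on ordered products, and the core property identifies their limits.

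\medskip
\noindent\textbf{Organization of the paper.}
The results are stated in Section~\ref{sec:setting}. Sections~\ref{sec:Green}--\ref{sec:dynamics} carry out the five steps in order. Appendix~\ref{app} proves the form of Bourgain's estimates that Section~\ref{sec:core} requires.

\section{Setting and main results}\label{sec:setting}

The constants $m,g>0$ are fixed. We equip $\TT^2=(\mathbb R/2\pi\mathbb Z)^2$ with the Haar measure $\dd x$ of \emph{total mass one}; all kernels and delta functions refer to this measure.

\subsection{The $\Phi^4_2$ measure and the cubic NLS flow}

Let $\gH=L^2(\TT^2)$, $e_p(x)=\ee^{\ii p\cdot x}$, $u_p=\langle e_p,u\rangle$, $h=-\Delta+m$, and $h_p=|p|^2+m$. The complex Gaussian measure $\mu_0$ has covariance $h^{-1}$. Let $\Pi_N$ project onto the modes $|p|\le N$, and put $\sigma_N=\sum_{|p|\le N}h_p^{-1}$. For $u\in\Pi_N\gH$,
\[
 \wick{|u|^2}=|u|^2-\sigma_N,\qquad \wick{|u|^2u}=(|u|^2-2\sigma_N)u,\qquad
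 \wick{|u|^4}=|u|^4-4\sigma_N|u|^2+2\sigma_N^2.
\]
We recall some standard facts \cite{S74,OT18}. The Fourier coefficients of the Wick powers of $\Pi_Nu$ converge in every $L^r(\mu_0)$, $r<\infty$. Nelson's estimate
\begin{equation}\label{eq:Nelson}
 \sup_N\int\exp\Big(-\alpha\int\wick{|\Pi_Nu|^4}-\alpha'\int\wick{|\Pi_Nu|^2}\Big)\dd\mu_0<\infty
\end{equation}
holds locally uniformly in $\alpha>0$ and $\alpha'\in\mathbb R$. Both facts remain true, with the same limits, for square frequency cutoffs. We set
\[
 V=\frac g2\int\wick{|u|^4},\qquad \dd\nu=\mathfrak Z^{-1}\ee^{-V}\dd\mu_0.
\]
The algebra $\mathscr P$ of polynomials in finitely many $u_p,\bar u_p$ is dense in $L^r(\nu)$ for $r<\infty$.

Define the vector fields
\[
 X_N(u)=-\ii\Pi_N\big(hu+g\,\wick{|\Pi_Nu|^2\Pi_Nu}\big),\qquad
 X(u)=-\ii\big(hu+g\,\wick{|u|^2u}\big).
\]
For a function $F$ of finitely many modes, let $\Lcal_NF=DF[X_N]$ and $\Lcal_0F=DF[X]$. The flow of $X_N$ on $\Pi_N\gH$ is denoted by $S^N_t$. Bourgain's theorem \cite{B96} (see also \cite[Section~1.3]{OW25}) provides a $\nu$-preserving measurable flow $S_t$ such that
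\begin{equation}\label{eq:Bourgain}
 S^N_t\Pi_Nu\longrightarrow S_tu\quad\text{in }C_{\rm loc}(\mathbb R;H^{-1})
 \quad\text{for $\nu$-almost every }u.
\end{equation}
Thus $\mathcal U(t)F=F\circ S_t$ is a strongly continuous unitary group on $L^2(\nu)$. Its generator is called $\Lcal$.

\subsection{Dilute quantum Gibbs states}

For each small $\lambda>0$, let $v=v_\lambda\ge0$ be a bounded radial function supported in $\{|x|\le\varepsilon_\lambda\}$. Let $f$ be the radial solution of
\[
 -2\Delta f+\lambda vf=0\quad\text{in }\{|x|<1\},\qquad f=1\quad\text{on }\TT^2\setminus\{|x|<1\}.
\]
Then $0\le f\le1$, and $f(x)=\log(|x|/a_\lambda)/\log(1/a_\lambda)$ for $\varepsilon_\lambda\le|x|\le1$, where $a_\lambda$ is the scattering length of $\lambda v$ \cite{LY01}. The divergence theorem gives
\[
 g_\lambda:=\int w\,\dd x=\frac1{\pi\lambda\log(1/a_\lambda)},\qquad w:=vf.
\]
We assume that, as $\lambda\downarrow0$ and for some fixed $A<\infty$,
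\begin{equation}\label{eq:assumption}
 \varepsilon_\lambda=o(\lambda^{1/2}),\qquad g_\lambda\longrightarrow g,\qquad \int v\,\dd x\le\lambda^{-A}.
\end{equation}
On the bosonic Fock space over $\gH$, with number operator $\mathcal N$, we consider
\begin{equation}\label{eq:H}
 \HH_\lambda=\bigoplus_{n\ge0}\Big(\sum_{j=1}^n(-\Delta_j-\vartheta)+\lambda\sum_{i<j}v(x_i-x_j)\Big),
 \qquad \vartheta=2g_\lambda\sum_{p\in\mathbb Z^2}c_p-m,\qquad c_p=\frac\lambda{\ee^{\lambda h_p}-1}.
\end{equation}
Note that $0\le\vartheta\le C|\log\lambda|$. Lemma~\ref{lem:number} shows that $\mathcal Z_\lambda=\Tr\ee^{-\lambda\HH_\lambda}$ is finite for small $\lambda$. We write
\[
 \Gamma_\lambda=\mathcal Z_\lambda^{-1}\ee^{-\lambda\HH_\lambda},\qquad
 \omega_\lambda(B)=\Tr(B\Gamma_\lambda),\qquad
 \UU_\lambda(t)B=\ee^{\ii t\HH_\lambda}B\ee^{-\ii t\HH_\lambda}.
\]

\subsection{Wick quantization and density matrices}

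Let $b(x)=\sum_pe_p(x)b_p$ be $\sqrt\lambda$ times the usual annihilation field, so that $[b(x),b^*(y)]=\lambda\delta(x-y)$. For $P\in\mathscr P$, the operator $\OpW(P)$ is obtained by substituting $b_p$ for $u_p$ and $b_p^*$ for $\bar u_p$, with all creators on the left. The rescaled density matrix $\gamma_\lambda^{(k)}=k!\lambda^k\Gamma_\lambda^{(k)}$ is the operator with kernel
\[
 \gamma^{(k)}_\lambda(x;x')=\omega_\lambda\big(b^*(x_1')\cdots b^*(x_k')b(x_1)\cdots b(x_k)\big).
\]

\subsection{Main results}

\begin{theorem}\label{thm:main}
Assume \eqref{eq:assumption}. Then the following limits hold as $\lambda\downarrow0$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.2em]
\item For every $k\ge1$,
\[
 \gamma_\lambda^{(k)}\longrightarrow\int|u^{\otimes k}\rangle\langle u^{\otimes k}|\,\dd\nu(u)
 \qquad\text{in the Hilbert--Schmidt norm.}
\]
\item For every $J\ge1$ and $P_1,\dots,P_J\in\mathscr P$, locally uniformly in $(t_1,\dots,t_J)\in\mathbb R^J$,
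\[
 \Tr\Big(\prod_{j=1}^J\UU_\lambda(t_j)\big(\OpW(P_j)\big)\,\Gamma_\lambda\Big)
 \longrightarrow\int\prod_{j=1}^JP_j(S_{t_j}u)\,\dd\nu(u).
\]
\end{enumerate}
\end{theorem}

To illustrate \eqref{eq:assumption}, let $W\ge0$ be bounded, radial, compactly supported, and nonzero. If $v=\varepsilon^{-2}W(\cdot/\varepsilon)$ with $\varepsilon=\lambda^\eta$ and $\eta>1/2$, the theorem holds with $g=\int v\,\dd x$. This is the dilute case of the scaling used in \cite{FKSS25,JR26,L26}. If instead $\lambda v=\varepsilon^{-2}W(\cdot/\varepsilon)$, then $a_\lambda$ is a constant multiple of $\varepsilon$, and the theorem holds with $\varepsilon=\ee^{-1/(\pi g\lambda)}$, whatever the shape and strength of $W$. No positivity of $\widehat v$ is needed. The last condition in \eqref{eq:assumption} excludes true hard cores, and we do not discuss the partition function.

Part (ii) relies on the following classical result.

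\begin{theorem}\label{thm:core}
The operator $\Lcal_0$ with domain $\mathscr P$ is essentially skew-adjoint in $L^2(\nu)$, and its closure is $\Lcal$. Consequently, if $t\mapsto\varrho_t\in L^2(\nu)$ is weakly continuous and
\[
 \int P\varrho_t\,\dd\nu-\int P\varrho_0\,\dd\nu=\int_0^t\!\int(\Lcal_0P)\varrho_r\,\dd\nu\,\dd r\qquad(P\in\mathscr P),
\]
then $\varrho_t=\varrho_0\circ S_{-t}$.
\end{theorem}

For the Hartree equation, \cite{NZZ26} proves uniqueness among nonnegative bounded densities and leaves the core property undecided. Related uniqueness questions for Liouville operators of particle systems and fluids are studied in \cite{MPP78,AF02,G20}.

\subsection{Outline of the proof}\label{subsec:outline}

For $0\le s\le1$, set
\[
 \langle B,B'\rangle_s=\Tr(B^*\Gamma_\lambda^sB'\Gamma_\lambda^{1-s}),\qquad
 \|B\|_s=\|\Gamma_\lambda^{s/2}B\Gamma_\lambda^{(1-s)/2}\|_{\HS}.
\]
Thus $\|B\|_0^2=\omega_\lambda(B^*B)$ and $\|B\|_1=\|B^*\|_0$. These norms are invariant under $\UU_\lambda(t)$, and an eigenbasis expansion shows that $s\mapsto\|B\|_s$ is log-convex. Theorem~\ref{thm:main}(ii) is deduced in Section~\ref{sec:dynamics} from four statements.

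\begin{description}[leftmargin=3.2em,labelwidth=2.4em,labelsep=0.6em,style=multiline]
\item[\textup{(E)}] \emph{Equilibrium.} For $P\in\mathscr P$, one has $\omega_\lambda(\OpW(P))\to\int P\,\dd\nu$.
\item[\textup{(T)}] \emph{Traciality.} If $B,B'$ are fixed products of operators $\UU_\lambda(t_j)b_{p_j}$ and their adjoints, then $\omega_\lambda(BB')-\omega_\lambda(B'B)\to0$ uniformly in the times.
\item[\textup{(G)}] \emph{Generators.} For $p\in\mathbb Z^2$ and $Q\in\mathscr P$, locally uniformly in $t$,
\[
 \Big\|\UU_\lambda(t)b_p-b_p-\int_0^t\UU_\lambda(r)\OpW(Q)\,\dd r\Big\|_0
 \le|t|\,\|\Lcal_0u_p-Q\|_{L^2(\nu)}+o(1).
\]
\item[\textup{(U)}] \emph{Uniqueness.} $\mathscr P$ is a core for $\Lcal$.
\end{description}
The central estimate is Proposition~\ref{prop:force}. In Section~\ref{sec:equilibrium} it yields (E), (T), (G), and Theorem~\ref{thm:main}(i). The proof of (U) in Section~\ref{sec:core} is independent of the quantum problem.

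From now on $\lambda$ is small, and we drop it from $\HH_\lambda$ and $\Gamma_\lambda$. The letter $\Lambda$ stands for a quantity $C|\log\lambda|^C$. The constant $C$ may change from line to line and may depend on the number of fields involved, but not on $\lambda$.

\section{Imaginary-time correlations of the dilute gas}\label{sec:Green}

This section contains the a priori estimates. We first study two particles, then bound the many-body correlation functions and the particle number, and finally record an integration by parts formula.

\subsection{Two-body scattering}

Let $\pp_t$ be the kernel of $\ee^{t\Delta}$, so $\int\pp_t=1$ and $\pp_t\le C(1+t^{-1})$. Define
\[
 H=-2\Delta+\lambda v,\qquad f_t=\ee^{-tH}1,\qquad \gf(t)=\int vf_t,\qquad
 \QQ_t=\ee^{t(\Delta_x+\Delta_y-\lambda v(x-y))}.
\]
By the Feynman--Kac formula, $f_t$ and $\gf(t)$ decrease in $t$. Moreover, $\QQ_t1=f_t(x-y)$, and the kernel of $\QQ_t$ lies between $0$ and $\pp_t\otimes\pp_t$.

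\begin{lemma}\label{lem:scattering}
Fix $B\ge1$. For $\lambda^B\le t\le\lambda$,
\[
 \int v|f_t-f|\le\Lambda\lambda,\qquad t\,\gf(t)\le\int_0^t\gf(r)\,\dd r\le Ct.
\]
\end{lemma}

\begin{proof}
The function $rf'(r)$ is nonnegative and increasing on $(0,1)$. Hence $0\le1-f\le C\lambda\log_+(1/|x|)$. Also $Hf=\mathfrak s$, where $\mathfrak s$ is the uniform measure on $\{|x|=1\}$ of mass $\lambda g_\lambda$. On the support of $v$ we therefore have
\[
 0\le f-\ee^{-tH}f\le\int_0^t\ee^{2r\Delta}\mathfrak s\,\dd r=O(\lambda^\infty),\qquad
 0\le f_t-\ee^{-tH}f\le f_{t/2}\|\ee^{t\Delta}(1-f)\|_\infty\le\Lambda\lambda f_{t/2}.
\]
It follows that
\[
 |\gf(t)-g_\lambda|\le\int v|f_t-f|\le\Lambda\lambda\,\gf(t/2)+O(\lambda^\infty).
\]
Since $\gf\le\lambda^{-A}$, finitely many iterations give $\gf(t)\le C$, and then the first estimate. For the second, use $\gf\le\lambda^{-A}$ on $[0,\lambda^{A+B}]$ and $\gf\le C$ on the rest of $[0,t]$.
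\end{proof}

\subsection{Pointwise bounds}

Write $b(\varphi)=\int\varphi\,b$, $b^*(\varphi)=\int\varphi\,b^*$, and $b_2(\Phi)=\iint\Phi(x,y)b(x)b(y)$, all linear in the test function. The canonical commutation relations give
\begin{align}
 [b(x),\HH]&=(-\Delta-\vartheta)b(x)+\JJ(x),\qquad \JJ(x):=\int v(x-y)b^*(y)b(y)b(x)\,\dd y,\label{eq:comm1}\\
 [b(x)b(y),\HH]&=\big(-\Delta_x-\Delta_y+\lambda v(x-y)-2\vartheta\big)b(x)b(y)+\JJ(x)b(y)+\JJ(y)b(x).\label{eq:comm2}
\end{align}
We use square brackets for imaginary time: $B[\tau]=\ee^{\tau\HH}B\ee^{-\tau\HH}$. For $\tau_1\le\dots\le\tau_n\le\tau_1+\lambda$, put
\[
 \langle B_n[\tau_n]\cdots B_1[\tau_1]\rangle
 =\mathcal Z_\lambda^{-1}\Tr\big(\ee^{-(\lambda+\tau_1-\tau_n)\HH}B_n\ee^{-(\tau_n-\tau_{n-1})\HH}\cdots\ee^{-(\tau_2-\tau_1)\HH}B_1\big).
\]
Inside $\langle\cdot\rangle$, times are taken modulo $\lambda$ and factors are always put in time order, with normal order at equal times. Since $v$ is bounded, all manipulations below are legitimate in each particle-number sector, and the sums over sectors converge by Lemma~\ref{lem:number}.

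Write $B\preceq B'$ if $B'-B$ maps nonnegative functions to nonnegative functions. The operators $\ee^{-t\HH}$, $b(\varphi)$, and $b^*(\varphi)$ are $\succeq0$ when $\varphi\ge0$. In the Feynman--Kac formula, discard the interaction of one particle, or of one pair, with all the others. This gives, for $\varphi,\Phi\ge0$,
\begin{equation}\label{eq:shift}
 b(\varphi)\ee^{-t\HH}\preceq\ee^{t\vartheta}\ee^{-t\HH}b(\ee^{t\Delta}\varphi),\qquad
 b_2(\Phi)\ee^{-t\HH}\preceq\ee^{2t\vartheta}\ee^{-t\HH}b_2(\QQ_t\Phi).
\end{equation}
We call the second inequality a \emph{pair shift}. In an upper bound, it moves two annihilators from time $\tau$ to time $\tau-t$, provided no creator lies between. Applied to $\JJ(\varphi)$ with $t\le\lambda$, it leaves three fields integrated against a positive measure of mass at most $C\|\varphi\|_1\gf(t)$. The adjoint inequalities move creators forward.

\begin{lemma}\label{lem:Green}
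Let $\theta_{ij}\in(0,\lambda]$ be congruent to $\tau_i-\tau_j'$ modulo $\lambda$. Then
\begin{equation}\label{eq:Green}
 0\le\Big\langle\prod_{i=1}^kb(x_i)[\tau_i]\prod_{j=1}^kb^*(x'_j)[\tau'_j]\Big\rangle
 \le\Lambda\sum_{\pi\in\mathcal S_k}\prod_{i=1}^k\Big(1+\lambda\pp_{\theta_{i\pi(i)}}(x_i-x'_{\pi(i)})\Big)
\end{equation}
in each of the following cases:
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=2.2em]
\item $\vartheta$ is replaced by $-m$, and $v$ by any bounded nonnegative potential;
\item $\HH$ is given by \eqref{eq:H}, and $\omega_\lambda((\lambda\mathcal N)^l)\le\Lambda$ for each fixed $l$.
\end{enumerate}
\end{lemma}

\begin{proof}
We argue by induction on $k$, after smearing the fields with smooth probability densities. In case (b), put $T=1/|\log\lambda|$, so that $\ee^{T\vartheta}\le C$. Move one annihilator to the right by \eqref{eq:shift}, using cyclicity whenever it reaches the end of the trace. Stop at the right end after a time in $[T,T+\lambda]$. Each passage through a creator produces a term in which both fields are deleted. For the pair $(i,j)$, the coefficients of these terms add up to at most
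\[
 C\lambda\sum_{0\le l\le2T/\lambda}\pp_{\theta_{ij}+l\lambda}\le C\lambda\pp_{\theta_{ij}}+C|\log\lambda|,
\]
and the induction hypothesis applies to the remaining fields. Do this for every annihilator, and then move every creator to the left in the same way. A field that has been moved carries a test function bounded by $C/T$, so every factor $1+\lambda\pp_\theta$ attached to it is bounded. The only term without deletions is an equal-time expectation of $2k$ fields whose test functions have $L^2$ norm at most $CT^{-1/2}$. It is bounded by $CT^{-k}\omega_\lambda((1+\lambda\mathcal N)^k)\le\Lambda$.

In case (a), move only the annihilators and let $T\to\infty$. The term without deletions vanishes because of the factor $\ee^{-mT}$, and $\lambda\sum_{l\ge0}\ee^{-ml\lambda}\pp_{\theta+l\lambda}\le\lambda\pp_\theta+C|\log\lambda|$.
\end{proof}

We call the factors $1+\lambda\pp_\theta$ in \eqref{eq:Green} \emph{lines}. A line is bounded by $C\lambda/\theta$, and its integral over either endpoint is $1+\lambda$.

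\subsection{Moment bounds for the particle number}

The next lemma verifies the hypothesis in case (b). Its proof uses only case (a).

\begin{lemma}\label{lem:number}
One has $\mathcal Z_\lambda<\infty$ and $\omega_\lambda(\ee^{\lambda\mathcal N/2})\le\ee^{\Lambda}$.
\end{lemma}

\begin{proof}
Let $Z(\alpha)$ be the partition function with chemical potential $-m$ and potential $\alpha v$. Let $Z_n$ be the contribution of the $n$-particle sector to $\mathcal Z_\lambda$. It suffices to prove
\begin{equation}\label{eq:Z}
 \mathcal Z_\lambda\ge\ee^{-\Lambda}Z(0),\qquad Z_n\le2\ee^{-\lambda n}Z(0)\quad\text{for }\lambda n\ge C|\log\lambda|.
\end{equation}

\emph{Lower bound.} Put $t=\lambda/3$, and define $f^\alpha_t$ as $f_t$ with $\alpha v$ in place of $v$. The quantity $-\partial_\alpha\log Z(\alpha)$ is the expectation of $\frac12\iint v(x-y)b^*(x)b^*(y)b(y)b(x)$ in the corresponding state. Shift both pairs by $t$. All lines then have $\theta=\lambda/3$, so Lemma~\ref{lem:Green}(a) gives $-\partial_\alpha\log Z(\alpha)\le\Lambda\int v(f_t^\alpha)^2$. By Duhamel's formula,
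\[
 -\partial_\alpha\int f_t^\alpha=\lambda\int_0^t\!\int vf_r^\alpha f_{t-r}^\alpha\,\dd r\ge\lambda t\int v(f_t^\alpha)^2.
\]
Hence
\[
 \log\frac{Z(0)}{Z(1)}\le\frac\Lambda{\lambda t}\int(1-f_t)=\frac\Lambda t\int_0^t\gf\le\Lambda .
\]
Since $\mathcal Z_\lambda\ge Z(1)$, the first bound in \eqref{eq:Z} follows.

\emph{Upper bound.} Represent $Z_n$ by $n$ Brownian paths $X_i$ of duration $\lambda$, whose endpoints are a permutation of their starting points. Call a path fast if the displacement of its lift to $\mathbb R^2$ exceeds $R\sqrt\lambda$, and slow otherwise. The part of $\pp_\lambda$ carried by fast paths is at most $2\ee^{-R^2/8}\pp_{2\lambda}$. For any set $I$ of labels, as in \cite[Appendix~C]{NZZ26},
\[
 \Tr\big(P_{\rm sym}\ee^{\lambda\sum_j\Delta_j}\ee^{\lambda\sum_{j\in I}\Delta_j}\big)\le\Tr\big(P_{\rm sym}\ee^{\lambda\sum_j\Delta_j}\big)\le\ee^{\lambda mn}Z(0).
\]
Sum over $I$ with $|I|\ge n/2$, and fix $R$ large. Configurations with at least $n/2$ fast paths then contribute at most $\ee^{-n}\ee^{\lambda(\vartheta+m)n}Z(0)$ to $Z_n$.

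For the other configurations, condition on the lifted endpoints, so that the paths become independent bridges. Let $k$ be an integer of order $|\log\lambda|$, and tile $\TT^2$ by $O(1/\lambda)$ squares of side at most $\sqrt\lambda$. If $\lambda n\ge Ck$, there are at least $n/(4k)$ disjoint groups of $k$ slow paths, each group starting in a single square. Keep only the interactions within groups, and use $v\ge w$. For one group, set
\[
 Y=\sum_{i<j}Y_{ij},\qquad Y_{ij}=\lambda\int_{\lambda/3}^{2\lambda/3}w(X_i(r)-X_j(r))\,\dd r.
\]
On this time interval, the density of $X_i(r)-X_j(r)$ is comparable to $1/\lambda$ on the support of $w$. Thus $\mathbb EY_{ij}\asymp\lambda$. The density of each $X_l(r)$ is at most $C/\lambda$, so $\mathbb E[Y_{il}\mid X_i]\le C\lambda$, and distinct pairs satisfy $\mathbb E[Y_{ij}Y_{i'l}]\le C\lambda^2$.

To bound $\mathbb EY_{ij}^2$, note that on $[0,2\lambda/3]$ a slow bridge has a bounded density with respect to Brownian motion. Since $\lambda w=2\Delta f+\mathfrak s$,
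\[
 \lambda\int_0^\lambda\ee^{2r\Delta}w\,\dd r=\ee^{2\lambda\Delta}f-f+\int_0^\lambda\ee^{2r\Delta}\mathfrak s\,\dd r\le C.
\]
The Markov property now gives $\mathbb EY_{ij}^2\le C\lambda$. Altogether, $\mathbb EY\asymp k^2\lambda$ and $\mathbb EY^2\le Ck^2\lambda$. For a small constant $\alpha\in(0,1)$,
\[
 \mathbb E\ee^{-Y}\le1-\alpha\mathbb EY+\alpha^2\mathbb EY^2\le\ee^{-ck^2\lambda}.
\]
By independence of the groups,
\[
 Z_n\le\ee^{\lambda(\vartheta+m)n}\big(\ee^{-n}+\ee^{-ck\lambda n/4}\big)Z(0).
\]
Taking $k$ to be a large multiple of $|\log\lambda|$ completes the proof of \eqref{eq:Z}.
\end{proof}

In particular, \eqref{eq:Green} holds for our Gibbs state. We will also use the following consequence. A product of boundedly many operators $\UU_\lambda(t)b_p$ and $\UU_\lambda(t)b_p^*$ has norm at most $C(1+\lambda n)^C$ on the $n$-particle sector. The sectors with $\lambda n>\Lambda$ contribute $O(\lambda^\infty)$ to every moment of $\mathcal N$. Hence such products may be treated as bounded operators of norm $\Lambda$ in the traces below.

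\subsection{The Schwinger--Dyson identity}

Let $\mathsf C_r=\lambda\ee^{-rh}(1-\ee^{-\lambda h})^{-1}$ for $0\le r\le\lambda$.

\begin{lemma}\label{lem:SD}
Let $Y$ be a product of smeared fields, with creators $b^*(\varphi_j')[\tau'_j]$. Let $Y_j$ be $Y$ with the $j$th creator deleted, and let $\theta_j\in(0,\lambda]$ be congruent to $\tau-\tau_j'$. For smooth $\varphi$,
\begin{equation}\label{eq:SD}
 \langle b(\varphi)[\tau]\,Y\rangle=\sum_j\Big(\int\varphi_j'\,\mathsf C_{\theta_j}\varphi\Big)\langle Y_j\rangle
 -\frac1\lambda\int_0^\lambda\big\langle\big(\JJ-(\vartheta+m)b\big)(\mathsf C_r\varphi)[\tau-r]\,Y\big\rangle\,\dd r.
\end{equation}
The adjoint identity holds for creators.
\end{lemma}

\begin{proof}
By \eqref{eq:comm1}, the integrand is the derivative of $r\mapsto\langle b(\mathsf C_r\varphi)[\tau-r]\,Y\rangle$ away from the points $\theta_j$. At $\theta_j$ this function drops by $\lambda(\int\varphi_j'\mathsf C_{\theta_j}\varphi)\langle Y_j\rangle$. Integrate once around the circle and use $\mathsf C_0-\mathsf C_\lambda=\lambda$.
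\end{proof}

The term containing $\JJ$ will always be estimated as follows. Let $d(r)$ be half the distance from $\tau-r$ back to the preceding time in $Y$, and shift the pair in $\JJ$ by $d(r)$. Lines joining two fields of $\JJ$ then have $\theta\ge\lambda/2$ and are bounded. The resulting mass is integrable, because Lemma~\ref{lem:scattering} gives
\begin{equation}\label{eq:gap}
 \frac1\lambda\int_0^\lambda\gf(d(r))\,\dd r\le C.
\end{equation}

\section{Approximation of the quantum generator}\label{sec:force}

We now compare the quantum force on a low mode with the classical one. Set
\[
 K=\lfloor\lambda^{-1/20}\rfloor,\qquad t_*=\lambda^{1+1/100},\qquad s_*=\lambda^{1/200}.
\]
Let $\square=\{p\in\mathbb Z^2:|p|_\infty\le K\}$, let $\Pi$ be the corresponding projection, and let $\sigma_\square=\sum_{p\in\square}h_p^{-1}$. The kernel $\Pi\delta_x$ satisfies $\|\Pi\delta_x\|_1\le\Lambda$ and $\lambda\|\Pi\delta_x\|_2^2\le1$. Since $w$ is even,
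\[
 \delta_\lambda:=\sum_q\big(\widehat w(q)-\widehat w(0)\big)c_q
 \quad\text{satisfies}\quad|\delta_\lambda|\le C\varepsilon_\lambda^2\sum_q|q|^2c_q\le C\varepsilon_\lambda^2/\lambda\longrightarrow0.
\]
For $p\in\square$, define
\[
 V_\lambda=\frac{g_\lambda}2\int\wick{|\Pi u|^4}+\delta_\lambda\int\wick{|\Pi u|^2},\qquad
 \Fs_p=h_pu_p+\partial_{\bar u_p}V_\lambda,\qquad D_p=[b_p,\HH].
\]

\begin{proposition}\label{prop:force}
Uniformly in $p\in\square$,
\[
 \int_0^1\|D_p-\OpW(\Fs_p)\|_s\,\dd s\le\Lambda\lambda^{1/200}.
\]
\end{proposition}

With $\JJ_p=\JJ(\bar e_p)$, the difference to be estimated is $\JJ_p-\JJ_p^{\rm cl}$, where
\begin{equation}\label{eq:Jcl}
 \JJ^{\rm cl}_p=g_\lambda\sum_{\substack{q,k,l\in\square\\k+l=p+q}}b_q^*b_kb_l+(\vartheta+m+\delta_\lambda-2g_\lambda\sigma_\square)b_p.
\end{equation}
The cubic sum equals $\int\bar e_p(x)b^*(\Pi\delta_x)b(\Pi\delta_x)^2\dd x$. Hence \eqref{eq:Green} gives
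\begin{equation}\label{eq:Jcl-bound}
 \|b_p\|_s+\|\JJ_p^{\rm cl}\|_s\le\Lambda\qquad(0<s<1).
\end{equation}

\subsection{The endpoints}

\begin{lemma}\label{lem:endpoints}
The integral of $\|\JJ_p\|_s$ over $[0,s_*]\cup[1-s_*,1]$ is at most $\Lambda s_*$.
\end{lemma}

\begin{proof}
Positivity gives $\|\JJ_p\|_s^2\le\langle\JJ(1)^*[s\lambda]\,\JJ(1)\rangle$. Let $d=\lambda\min\{s,1-s\}/3$. Shift the two annihilators of $\JJ(1)$ back by $d$, and the two creators of $\JJ(1)^*$ forward by $d$. Each vertex becomes a translation-invariant measure of mass at most $C\gf(d)$.

If $s\le1/2$, the only line with $\theta<\lambda/6$ joins the creator at time $0$ to the annihilator at time $s\lambda$. If $s>1/2$, such lines can only join the two shifted pairs. In both cases there are at most two of them, they connect different vertices, and $\theta\ge d$. Integrating over the relative position of the vertices, we find
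\[
 \|\JJ_p\|_s^2\le\Lambda\,\gf(d)^2(1+\lambda^2/d).
\]
Now use $\gf(d)\le\lambda^{-A}$ for $d\le\lambda^{2A+4}$ and $\gf(d)\le C$ otherwise.
\end{proof}

\subsection{Removing the short-range correlations}

For the rest of this section, $s_*\le s\le1-s_*$. Consider a time-ordered monomial $B$ of degree at most five, with times in $[-2t_*,2t_*]$, whose kernel is a measure of total variation $\mathfrak m$. Then $\|B\|_s^2=\langle B^*[s\lambda]\,B\rangle$. Lines between $B$ and $B^*[s\lambda]$ have $\theta\ge s_*\lambda/2$. If no annihilator of $B$ is later than a creator of $B$, all other lines have $\theta\ge\lambda/2$. In that case
\begin{equation}\label{eq:crude}
 \|B\|_s\le\Lambda s_*^{-3}\,\mathfrak m.
\end{equation}
Factors $b_q$ or $b_q^*$ may occur anywhere in the time order, since lines ending on them integrate to $1+\lambda$.

Define the smoothed vertex
\[
 \widetilde\JJ_p=\iint\bar e_p(x)v(x-y)\,b^*(\ee^{t_*\Delta}\delta_y)[t_*]\;b_2(\QQ_{t_*}\delta_{(x,y)})[-t_*]\,\dd x\,\dd y.
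\]

\begin{lemma}\label{lem:smooth}
One has $\|\JJ_p-\widetilde\JJ_p\|_s\le\Lambda s_*^{-3}t_*$.
\end{lemma}

\begin{proof}
Equations \eqref{eq:comm1} and \eqref{eq:comm2} give the Duhamel formulas
\begin{align*}
 b_2(\Phi)&=\ee^{2t_*\vartheta}b_2(\QQ_{t_*}\Phi)[-t_*]
 -\int_0^{t_*}\ee^{2r\vartheta}\iint(\QQ_r\Phi)(x',y')\big(\JJ(x')b(y')+\JJ(y')b(x')\big)[-r]\,\dd r,\\
 b^*(\varphi)&=\ee^{t_*\vartheta}b^*(\ee^{t_*\Delta}\varphi)[t_*]-\int_0^{t_*}\ee^{r\vartheta}\JJ^*(\ee^{r\Delta}\varphi)[r]\,\dd r.
\end{align*}
Insert the first formula for $b(x)b(y)$ in $\JJ_p$. In the remainder, shift the pair of the new vertex $\JJ$ back by $t_*$. The result is a monomial of degree five, with creators at times $0,-r$, annihilators at times $-r,-r-t_*$, and mass at most $C\gf(r)\gf(t_*)$. By \eqref{eq:crude} and Lemma~\ref{lem:scattering}, its integral over $r$ has norm at most $\Lambda s_*^{-3}t_*$.

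In the main term, insert the second formula for $b^*(y)$. In the new remainder, shift the two creators of $\JJ^*$ forward by $t_*$. The mass is at most $C\gf(t_*)^2$, and \eqref{eq:crude} applies again. What is left is $\ee^{3t_*\vartheta}\widetilde\JJ_p$. Since $\ee^{3t_*\vartheta}-1\le\Lambda t_*$, one more use of \eqref{eq:crude} finishes the proof.
\end{proof}

\subsection{Removing the high modes}

In Fourier variables,
\[
 \widetilde\JJ_p=\sum_{k+l=p+q}M(q,k,l)\,b_q^*[t_*]\,b_k[-t_*]\,b_l[-t_*],\qquad
 M(q,k,l)=\ee^{-t_*|q|^2}\big\langle e_p\otimes e_q,\,v\,\QQ_{t_*}(e_k\otimes e_l)\big\rangle.
\]
Let $\widetilde\JJ_p^\square$ be the part of this sum with $q,k,l\in\square$, and set
\[
 L_p=\widetilde\JJ^\square_p+\Sigma_p\,b_p[-t_*],\qquad
 \Sigma_p=\sum_{q\notin\square}\big(M(q,p,q)+M(q,q,p)\big)\ee^{2t_*h_q}c_q.
\]
Since $|M|\le\gf(t_*)\le C$, we have $|\Sigma_p|\le\Lambda$.

\begin{lemma}\label{lem:high}
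One has $\|\widetilde\JJ_p-L_p\|_s^2\le\Lambda K^{-1}(\lambda/t_*)^4\le\Lambda\lambda^{1/100}$.
\end{lemma}

\begin{proof}
Call a monomial of degree $n\le3$ \emph{regular} if the modulus of its kernel is at most $(\ee^{t_*\Delta/2})^{\otimes n}\varrho$, where $\varrho$ is a positive measure of mass at most $\Lambda$ that is invariant under simultaneous translations. The vertex $\widetilde\JJ_p$ is regular: indeed $\QQ_{t_*}\le(\ee^{t_*\Delta/2})^{\otimes2}\QQ_{t_*/2}$ as kernels, and $\gf(t_*/2)\le C$. Applying $\Pi$ or $\Pi^\perp$ to a field preserves regularity, because $\|\Pi\delta_x\|_1\le\Lambda$. Hence
\[
 Y=(\widetilde\JJ_p-L_p)^*[s\lambda]
\]
is a sum of three regular monomials. Any line ending on a field of a regular monomial is bounded by $C\lambda/t_*$, whatever the times.

Write $\widetilde\JJ_p-\widetilde\JJ_p^\square=B_1+B_2+B_3$, corresponding to
\[
 q\notin\square;\qquad q\in\square,\ k\notin\square;\qquad q,k\in\square,\ l\notin\square.
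\]
In $\langle YB_i\rangle$, apply Lemma~\ref{lem:SD} to the field carrying $\Pi^\perp$. The symbol of $\mathsf C_r$ is $(\lambda+c_q)\ee^{-rh_q}$, and $c_q\le h_q^{-1}$. Bounding an $L^1$ norm by an $L^2$ norm, we obtain
\begin{equation}\label{eq:Chigh}
 \|\mathsf C_r\Pi^\perp\delta_x\|_1\le\Lambda\lambda+\Big(\sum_{q\notin\square}h_q^{-2}\Big)^{1/2}\le\frac CK.
\end{equation}
Three kinds of terms arise.

\emph{Contractions within $B_i$.} These vanish for $i=2,3$, since the creator has momentum in $\square$. For $i=1$ the time gap is $\lambda-2t_*$, and $\mathsf C_{\lambda-2t_*}$ has symbol $\ee^{2t_*h_q}c_q$. The two contractions give exactly $\langle Y\,\Sigma_pb_p[-t_*]\rangle$.

\emph{Contractions with $Y$.} At most four fields remain, and their correlation is at most $\Lambda(\lambda/t_*)^2$. By translation invariance of $\varrho$, the contracted kernel is integrated over the torus. Thus \eqref{eq:Chigh} bounds these terms by $\Lambda K^{-1}(\lambda/t_*)^2$.

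\emph{The integral in \eqref{eq:SD}.} The inserted vertex has a test function of $L^1$ norm at most $C/K$. After the pair shift described before \eqref{eq:gap}, there are at most four lines. Each either ends on a regular monomial or is bounded. By \eqref{eq:gap}, the total is at most $\Lambda K^{-1}(\lambda/t_*)^4$.

Since $\|\widetilde\JJ_p-L_p\|_s^2=\langle Y(B_1+B_2+B_3-\Sigma_pb_p[-t_*])\rangle$, the lemma follows.
\end{proof}

\subsection{Identification of the coefficients}

\begin{proof}[Proof of Proposition~\ref{prop:force}]
By \eqref{eq:Jcl-bound} and the three preceding lemmas, it remains to prove
\begin{equation}\label{eq:L-Jcl}
 \|L_p-\JJ_p^{\rm cl}\|_s\le\Lambda\lambda^{1/200}\qquad(s_*\le s\le1-s_*).
\end{equation}
In time $t_*$, a Brownian path moves farther than $\sqrt{t_*}|\log\lambda|$ with probability $O(\lambda^\infty)$. The Feynman--Kac formula therefore gives
\[
 |\QQ_{t_*}(e_k\otimes e_l)-f_{t_*}\,e_k\otimes e_l|\le\Lambda\sqrt{t_*}(|k|+|l|)f_{t_*}+O(\lambda^\infty).
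\]
With Lemma~\ref{lem:scattering} and $\int v\le\lambda^{-A}$, this yields
\begin{equation}\label{eq:M}
 |M(q,k,l)-\widehat w(k-p)|\le\Lambda\sqrt{t_*}\,(1+|q|+|k|+|l|)\qquad(k+l=p+q).
\end{equation}
We also have $|\nabla\widehat w|\le C\sqrt\lambda$, $|c_q-h_q^{-1}|\le\lambda$, and
\[
 \sum_q|q|\ee^{2t_*h_q}c_q\le C\lambda^{-1/2},\qquad\sum_q(\ee^{2t_*h_q}-1)c_q\le Ct_*/\lambda.
\]
Up to errors of size $\Lambda(t_*/\lambda)^{1/2}=\Lambda\lambda^{1/200}$, it follows that
\[
 \Sigma_p\approx\sum_{q\notin\square}\big(\widehat w(0)+\widehat w(q)\big)c_q
 \approx2g_\lambda\sum_qc_q+\delta_\lambda-2g_\lambda\sigma_\square .
\]
By \eqref{eq:H}, this is the coefficient of $b_p$ in \eqref{eq:Jcl}.

The sum $\widetilde\JJ_p^\square$ has at most $CK^4$ monomials, each of norm at most $\Lambda$. By \eqref{eq:M}, replacing their coefficients by $g_\lambda$ costs at most $\Lambda K^5\sqrt\lambda\le\Lambda\lambda^{1/4}$.

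Finally, move the fields of $L_p$ from the times $\pm t_*$ to time $0$, one at a time, using
\[
 \partial_\tau b_k[\tau]=-\big((|k|^2-\vartheta)b_k+\JJ_k\big)[\tau]
\]
and its adjoint. After a pair shift by $t_*$ in each new vertex, \eqref{eq:crude} bounds the total error by $\Lambda K^6s_*^{-3}t_*\le\lambda^{1/2}$. This proves \eqref{eq:L-Jcl}.
\end{proof}

\section{Equilibrium limits and convergence of the generators}\label{sec:equilibrium}

This section draws the consequences of Proposition~\ref{prop:force}. We prove (T), compare the low modes with a classical Gibbs measure in total variation, and then obtain (E), (G), and Theorem~\ref{thm:main}(i).

\subsection{Commutators with the Gibbs state}

For a polynomial $P$, let $|P|_1$ be the sum of the moduli of its coefficients. Thus $|\Fs_p|_1\le CK^4$. Since $\partial_a(\Gamma^ab_p\Gamma^{1/2-a})=\lambda\Gamma^aD_p\Gamma^{1/2-a}$, Proposition~\ref{prop:force} and \eqref{eq:Jcl-bound} give
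\[
 \|[\Gamma^{1/2},b_p]\|_{\HS}\le\frac\lambda2\int_0^1\|D_p\|_s\,\dd s\le\Lambda\lambda K^2\qquad(p\in\square).
\]
By the Leibniz rule and the remark after Lemma~\ref{lem:number}, the same bound holds for every product $B$ of boundedly many time-evolved fields with momenta in $\square$. Writing
\[
 [\Gamma,B]=\Gamma^{1/2}[\Gamma^{1/2},B]+[\Gamma^{1/2},B]\Gamma^{1/2},
\]
we obtain (T), with error $\Lambda\lambda K^2$.

For $x,y>0$ and $a\in[0,1/2]$, the number $x^ay^{1/2-a}$ lies between $\sqrt x$ and $\sqrt y$. Hence, if $B=\OpW(P)$ and $P$ is a polynomial of bounded degree on $E:=\Pi\gH$, an eigenbasis expansion gives
\begin{equation}\label{eq:move}
 \|\Gamma^aB\Gamma^{1/2-a}-\Gamma^{a'}B\Gamma^{1/2-a'}\|_{\HS}\le\|[\Gamma^{1/2},B]\|_{\HS}\le\Lambda\lambda K^2|P|_1
 \qquad(0\le a,a'\le\tfrac12).
\end{equation}

\subsection{The lower symbol}

Let $\mathcal V$ be the coherent-state transform at scale $\lambda$ in the modes of $E$. It is an isometry from the Fock space into the space of $L^2$ functions on $E$ with values in the Fock space over $E^\perp$. The anti-Wick quantization and the lower symbol $\mu_\lambda$ of $\Gamma$ are defined by
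\[
 \OpA(\Phi)=\mathcal V^*\Phi\mathcal V,\qquad\int_E\Phi\,\dd\mu_\lambda=\omega_\lambda(\OpA(\Phi)).
\]
On polynomials, $\OpA$ is anti-normal ordering. Moreover,
\begin{equation}\label{eq:AW}
 [b_p,\OpA(\Phi)]=\lambda\OpA(\partial_{\bar u_p}\Phi),\qquad\|\OpA(\Phi)\|_s\le\|\Phi\|_{L^2(\mu_\lambda)}.
\end{equation}
For the identity, see \cite[Section~4.1]{NZZ26}. The inequality follows from $\mathcal V\mathcal V^*\le1$ for $s=0,1$, and then from log-convexity.

Let $\nu_\lambda$ be the probability measure proportional to $\ee^{-V_\lambda}\mu_0$; we use the same letter for its marginal on $E$. By \eqref{eq:Nelson}, $\dd\nu_\lambda/\dd\mu_0\to\dd\nu/\dd\mu_0$ in every $L^r(\mu_0)$. Since $\Gamma$ is injective, $\mu_\lambda=G_\lambda^2\nu_\lambda$ for a smooth, strictly positive function $G_\lambda$ on $E$.

\begin{lemma}\label{lem:Stein}
Uniformly in $p\in\square$, one has $\|\partial_{\bar u_p}G_\lambda\|_{L^2(\nu_\lambda)}\le\Lambda\lambda^{1/200}$.
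\end{lemma}

\begin{proof}
Let $\Phi\in C_c^\infty(E)$ with $\|\Phi\|_{L^2(\mu_\lambda)}=1$. Put $B=\OpA(\bar\Phi)$ and $F=\OpW(\Fs_p)$. Since $\partial_s\langle B,b_p\rangle_s=\lambda\langle B,D_p\rangle_s$,
\[
 \int\partial_{\bar u_p}\Phi\,\dd\mu_\lambda=\lambda^{-1}\omega_\lambda([b_p,B^*])=\int_0^1\langle B,D_p\rangle_s\,\dd s.
\]
By Proposition~\ref{prop:force} and \eqref{eq:AW}, replacing $D_p$ by $F$ costs at most $\Lambda\lambda^{1/200}$.

The number $\langle B,F\rangle_s$ is the Hilbert--Schmidt product of $B\Gamma^{1/2}$ with $\Gamma^sF\Gamma^{1/2-s}$ when $s\le1/2$, and of $\Gamma^{1/2}B$ with $\Gamma^{s-1/2}F\Gamma^{1-s}$ when $s\ge1/2$. So \eqref{eq:move} gives $|\langle B,F\rangle_s-\langle B,F\rangle_0|\le\Lambda\lambda K^6$. Next,
\begin{align*}
 \Big|\langle B,F\rangle_0-\int\Phi\Fs_p\,\dd\mu_\lambda\Big|^2
 &\le\|(\mathcal VF-\Fs_p\mathcal V)\Gamma^{1/2}\|_{\HS}^2\\
 &=\omega_\lambda\big(F^*F-F^*\OpA(\Fs_p)-\OpA(\Fs_p)^*F+\OpA(|\Fs_p|^2)\big).
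\end{align*}
The four operators on the right are orderings of the same polynomial $|\Fs_p|^2$. Their leading terms cancel, and the right side is at most $\Lambda\lambda K^8$. We conclude that
\[
 \Big|\int(\partial_{\bar u_p}\Phi-\Fs_p\Phi)\,\dd\mu_\lambda\Big|\le\Lambda\lambda^{1/200}.
\]
After an integration by parts, this integral is $-2\int\Phi G_\lambda\,\partial_{\bar u_p}G_\lambda\,\dd\nu_\lambda$. The functions $\Phi G_\lambda$ are dense in the unit sphere of $L^2(\nu_\lambda)$, and the lemma follows.
\end{proof}

For real $G$, let $|\nabla G|^2=2\sum_ph_p^{-1}|\partial_{\bar u_p}G|^2$ be the squared Cameron--Martin gradient. The next proof combines an entropy bound with irreducibility, in the spirit of \cite{A98}.

\begin{lemma}\label{lem:Poincare}
For small $\lambda$ and smooth real $G\in L^2(E,\nu_\lambda)$,
\[
 \operatorname{Var}_{\nu_\lambda}(G)\le C\int|\nabla G|^2\,\dd\nu_\lambda.
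\]
\end{lemma}

\begin{proof}
By truncation, it suffices to consider functions that are constant outside a compact set. If the claim fails, there are $\lambda_n\to0$ and such functions $G_n$ for which, with $V_n=V_{\lambda_n}$ and $\psi_n=G_n\ee^{-V_n/2}$,
\[
 \int\psi_n^2\,\dd\mu_0=1,\qquad\int\psi_n\ee^{-V_n/2}\dd\mu_0=0,\qquad
 \mathcal E_n:=\int|\nabla G_n|^2\ee^{-V_n}\dd\mu_0\longrightarrow0.
\]
Let $\mathsf N$ be the Ornstein--Uhlenbeck operator of $\mu_0$. It multiplies the quartic part of $V_n$ by $4$ and the quadratic part by $2$, so \eqref{eq:Nelson} applies to $\mathsf NV_n$. Gross's logarithmic Sobolev inequality \cite{G75} and the entropy inequality give
\[
 \mathcal E_n=\int\Big|\nabla\psi_n+\frac{\psi_n}2\nabla V_n\Big|^2\dd\mu_0
 \ge\int\Big(|\nabla\psi_n|^2+\frac{\psi_n^2}2\mathsf NV_n\Big)\dd\mu_0
 \ge\frac14\operatorname{Ent}_{\mu_0}(\psi_n^2)-\frac14\log\int\ee^{-2\mathsf NV_n}\dd\mu_0.
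\]
Thus $(\psi_n^2)$ is uniformly integrable.

Take $\chi\in C_c^\infty((-2,2);[0,1])$ equal to one on $[-1,1]$. Apply the Gaussian Poincar\'e inequality to $\chi(V_n/R)\arctan G_n$. Since $V_n$ and $\nabla V_n$ are bounded in $L^2(\mu_0)$,
\[
 \operatorname{Var}_{\mu_0}(\arctan G_n)\le C\ee^{2R}\mathcal E_n+CR^{-2}\qquad(R\ge1).
\]
Hence a subsequence of $G_n$ converges in probability to a constant $c\in[-\infty,\infty]$. The normalization of $\psi_n$ forces $c$ to be finite. Uniform integrability then gives $\psi_n\to c\,\ee^{-V/2}$ in $L^2(\mu_0)$. The second condition on $\psi_n$ implies $c=0$, which contradicts the first.
\end{proof}

Since $\sum_{p\in\square}h_p^{-1}\le\Lambda$, the two lemmas yield
\begin{equation}\label{eq:TV}
 \|\mu_\lambda-\nu_\lambda\|_{\rm TV}\le C\operatorname{Var}_{\nu_\lambda}(G_\lambda)^{1/2}\le\Lambda\lambda^{1/200}.
\end{equation}

\subsection{Proof of (E), (G), and the convergence of density matrices}

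By \eqref{eq:Green} and the bounds on $\Pi\delta_x$, we have $\int|u(x)|^{2k}\dd\mu_\lambda\le\Lambda$ for each $k$. The same holds for $\nu_\lambda$ on $E$. Therefore \eqref{eq:TV} and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:moments}
 \Big|\int_E\Phi\,\dd(\mu_\lambda-\nu_\lambda)\Big|\le\Lambda\lambda^{1/400}
\end{equation}
whenever $\Phi$ is a product of boundedly many factors $u(x)$, $\bar u(x)$, or an integral of such products with total mass at most $\Lambda$. Statement (E) follows, because Wick and anti-Wick expectations of a fixed polynomial differ by at most $\Lambda\lambda$.

For (G), fix $p$ and $Q$. Reordering costs at most $\Lambda\lambda K^8$, and \eqref{eq:moments} applies to $|\ii\Fs_p+Q|^2$. Hence, for $s=0,1$,
\[
 \|\OpW(\ii\Fs_p+Q)\|_s^2=\int|\ii\Fs_p+Q|^2\dd\nu_\lambda+o(1)\longrightarrow\|\Lcal_0u_p-Q\|_{L^2(\nu)}^2.
\]
Convexity in $s$ gives both $\|B\|_{1/2}\le\max\{\|B\|_0,\|B\|_1\}$ and $\|B\|_{1/2}\le\int_0^1\|B\|_s\,\dd s$. With Proposition~\ref{prop:force}, we obtain
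\[
 \|\ii D_p+\OpW(Q)\|_{1/2}\le\|\Lcal_0u_p-Q\|_{L^2(\nu)}+o(1).
\]
Since $\partial_t\UU_\lambda(t)b_p=-\ii\UU_\lambda(t)D_p$, statement (G) holds in the norm $\|\cdot\|_{1/2}$. Applying \eqref{eq:move} to $b_p$ and $\OpW(Q)$, with $a=1/4$ and $a'=0$, converts this norm to $\|\cdot\|_0$.

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(i)}]
By \eqref{eq:Green}, the kernel of $\gamma_\lambda^{(k)}$ is bounded by $\Lambda$. So is the kernel of $\Pi_1^\perp\gamma^{(k)}_\lambda$, where $\Pi_1$ acts on $x_1$. Apply \eqref{eq:SD} to $b(\Pi^\perp\delta_{x_1})$ and integrate the absolute value over all positions. All the other external fields then carry the test function $1$. By \eqref{eq:Chigh} and \eqref{eq:gap}, the kernel of $\Pi_1^\perp\gamma^{(k)}_\lambda$ has $L^1$ norm at most $\Lambda/K$. Hence
\[
 \|\Pi_1^\perp\gamma^{(k)}_\lambda\|_{\HS}^2\le\Lambda/K\longrightarrow0.
\]
By symmetry and self-adjointness, it remains to consider $\Pi^{\otimes k}\gamma^{(k)}_\lambda\Pi^{\otimes k}$. Its kernel differs from $\int\prod_iu(x_i)\bar u(x_i')\,\dd\mu_\lambda$ by at most $\Lambda\lambda K^2$. By \eqref{eq:moments}, we may replace $\mu_\lambda$ by $\nu_\lambda$.

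Finally, $h^{-1}\in\HS$, so Wick's theorem gives $\|\langle u^{\otimes k},Bu^{\otimes k}\rangle\|_{L^2(\mu_0)}\le C\|B\|_{\HS}$. By duality, the $k$th moment operator of $\varrho\mu_0$ depends continuously, in $\HS$, on $\varrho\in L^2(\mu_0)$. The convergence of the densities of $\nu_\lambda$, and the strong convergence $\Pi\to1$, complete the proof.
\end{proof}

\section{Uniqueness for the Liouville operator}\label{sec:core}

In this section we prove Theorem~\ref{thm:core}. We first control the derivative of the Galerkin flow in a negative Sobolev space. We then test the Liouville operator on observables transported by this flow. The numbers $M,N\ge1$ are dyadic.

\subsection{The linearized Galerkin flow}

Let $\rho_N(u)=\|\Pi_Nu\|^2-\sigma_N$, and define the trilinear map
\[
 \mathcal T(y_1,y_2,y_3)_k=\sum_{\substack{k_1-k_2+k_3=k\\k_2\ne k_1,k_3}}y_{1,k_1}\bar y_{2,k_2}y_{3,k_3}-y_{1,k}\bar y_{2,k}y_{3,k}.
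\]
Then $\mathcal T(y):=\mathcal T(y,y,y)=(|y|^2-2\|y\|^2)y$. Let $T^N_t$ be the Hamiltonian flow of $\ii\partial_ty=hy+g\Pi_N\mathcal T(y)$ on $\Pi_N\gH$. Conservation of mass gives
\begin{equation}\label{eq:gauge}
 S^N_tu=\ee^{-2\ii gt\rho_N(u)}T^N_tu.
\end{equation}

Fix $\kappa=1/10$, $\beta=\frac12+\eta$, and $\beta'=\frac12-2\eta$, where $\eta>0$ is small. We use the norms $\|y\|_{X^{\kappa,\beta}}=\|\ee^{\ii th}y\|_{H^\beta_tH^\kappa_x}$. Let $\chi$ be the cutoff from the proof of Lemma~\ref{lem:Poincare}. Set $z_N=\chi(t)\ee^{-\ii th}\Pi_Nu$, with $z_{1/2}=0$ and $\rho_{1/2}=0$, and define
\[
 \mathcal D_M(u)=|\rho_M-\rho_{M/2}|+\sup_{\|y\|_{X^{\kappa,\beta}}\le1}\|\mathcal T(z_M+y)-\mathcal T(z_{M/2}+y)\|_{X^{\kappa,-\beta'}}.
\]
We recall Bourgain's trilinear estimate \cite{B93}; see \cite[Section~2.1]{OW25}. For each $\epsilon\in(0,\kappa)$ and all sufficiently small $\eta$,
\begin{equation}\label{eq:trilinear}
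 \|\mathcal T(y_1,y_2,y_3)\|_{X^{\kappa,-\beta'}}\le C\sum_{i=1}^3\|y_i\|_{X^{\kappa,\beta}}\prod_{j\ne i}\|y_j\|_{X^{\epsilon,\beta}}.
\end{equation}
It shows that $\mathcal D_M$ is a locally Lipschitz function of $\Pi_Mu$, with gradient at most $CM(1+\|\Pi_Mu\|)^2$. The following version of the probabilistic estimates of \cite{B96} is proved in Appendix~\ref{app}.

\begin{proposition}\label{prop:random}
There are $\eta,\gamma>0$ such that $\|\mathcal D_M\|_{L^r(\mu_0)}\le C_rM^{-2\gamma}$ for all $r<\infty$ and all $M$.
\end{proposition}

\begin{lemma}\label{lem:linearized}
Let $R$ be large and $\delta=R^{-2/\eta}$. If $u\in\Pi_N\gH$ satisfies $\mathcal D_M(u)\le2RM^{-\gamma}$ for all $M\le N$, then
\[
 \|DT^N_t(u)\|_{H^{-\kappa}\to H^{-\kappa}}\le C\qquad(|t|\le\delta),
\]
with $C$ independent of $N$ and $R$.
\end{lemma}

\begin{proof}
Summing over $M$ and using \eqref{eq:trilinear}, we see that $y\mapsto\mathcal T(z_N+y)$ is bounded by $CR$ on the unit ball of $X^{\kappa,\beta}$, with values in $X^{\kappa,-\beta'}$. This map is a real cubic polynomial, so its derivative obeys the same bound by polarization. On $[-\delta,\delta]$, the Duhamel operator with any initial time maps $X^{\kappa,-\beta'}$ to $X^{\kappa,\beta}$ with norm at most $C\delta^\eta=CR^{-2}$.

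The contraction principle therefore gives $T_t^Nu=z_N+y$ on $[-\delta,\delta]$, with $y$ in the unit ball. It also solves the linearized equation along this trajectory, for $H^\kappa$ data given at any time $t\in[-\delta,\delta]$. Evaluating that solution at time zero shows that $\|DT^N_t(u)^{-1}\|_{H^\kappa\to H^\kappa}\le C$. Since $T_t^N$ is symplectic,
\[
 \operatorname{Im}\langle DT_t^N(u)e,\varphi\rangle=\operatorname{Im}\langle e,DT^N_t(u)^{-1}\varphi\rangle\qquad(e,\varphi\in\Pi_N\gH),
\]
and the claim follows by duality.
\end{proof}

\subsection{The Galerkin error and the cutoff}

\begin{lemma}\label{lem:error}
Let $\mathfrak e_N=\Pi_NX-X_N$. Then $\|\mathfrak e_N\|_{H^{-\kappa}}+|D\rho_N[\mathfrak e_N]|\to0$ in $L^2(\nu)$.
\end{lemma}

\begin{proof}
By hypercontractivity and \eqref{eq:Nelson}, it suffices to work in $L^2(\mu_0)$. For $|p|\le N$, Wick's theorem gives
\begin{equation}\label{eq:tail}
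 \mathbb E|(\mathfrak e_N)_p|^2\le C\sum_{\substack{k_1-k_2+k_3=p\\\max|k_j|>N}}\frac1{h_{k_1}h_{k_2}h_{k_3}}\le C\frac{\log^2(2N)}{N^2}.
\end{equation}
Thus $\mathbb E\|\mathfrak e_N\|_{H^{-\kappa}}^2\le CN^{-2\kappa}\log^2(2N)$. Next,
\[
 D\rho_N[\mathfrak e_N]=2g\operatorname{Im}\big\langle\Pi_Nu,\wick{|u|^2u}-\wick{|\Pi_Nu|^2\Pi_Nu}\big\rangle.
\]
The second-chaos part of this inner product is $2\sigma_N\int(\wick{|u|^2}-\wick{|\Pi_Nu|^2})$, which is real. The variance of the fourth-chaos part is at most $C\sigma_N$ times the right side of \eqref{eq:tail}.
\end{proof}

Define
\[
 \chi_{N,R}(u)=\prod_{M\le N}\chi\big(M^\gamma\mathcal D_M(u)/R\big).
\]
This is a Lipschitz function of $\Pi_Nu$. Its support in $\Pi_N\gH$ is compact, since $|\rho_N|\le CR$ there, and Lemma~\ref{lem:linearized} applies on it. The $M$th factor equals one, and has vanishing gradient, almost everywhere outside the event $\{\mathcal D_M\ge RM^{-\gamma}\}$. By Proposition~\ref{prop:random}, this event has probability at most $C_k(RM^\gamma)^{-k}$ for every $k$. The gradient of $\mathcal D_M$ and the vector $\Pi_MX$ have $L^r$ norms at most $C_rM^C$. H\"older's inequality and summation over $M$ give
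\begin{equation}\label{eq:cutoff}
 \sup_N\Big(\|1-\chi_{N,R}\|_{L^2(\nu)}+\|\Lcal_0\chi_{N,R}\|_{L^2(\nu)}\Big)\le C_kR^{-k}\qquad\text{for every }k.
\end{equation}

\subsection{Polynomials form a core}

\begin{proof}[Proof of Theorem~\ref{thm:core}]
The flow $S^N_t$ preserves the truncated Gibbs measure $\nu^N$. For $P,Q\in\mathscr P$ and large $N$, it follows that
\[
 \Big\|P\circ S^N_t-P-\int_0^tQ\circ S^N_r\,\dd r\Big\|_{L^2(\nu^N)}\le|t|\,\|\Lcal_NP-Q\|_{L^2(\nu^N)}.
\]
Let $N\to\infty$, using \eqref{eq:Bourgain} and Fatou's lemma, and then let $Q\to\Lcal_0P$. This shows that $\Lcal$ extends $\Lcal_0|_{\mathscr P}$. Since $1-\Lcal$ has a bounded inverse, it remains to prove that $(1-\Lcal_0)\mathscr P$ is dense.

Suppose that $\zeta\in L^2(\nu)$ satisfies
\begin{equation}\label{eq:annihilator}
 \int\zeta\,\Lcal_0\Phi\,\dd\nu=\int\zeta\,\Phi\,\dd\nu
\end{equation}
for all $\Phi\in\mathscr P$. Polynomials are dense in the finite-dimensional Gaussian Sobolev spaces $W^{1,r}$, $r<\infty$. By H\"older's inequality, \eqref{eq:annihilator} therefore holds for bounded Lipschitz functions of finitely many modes.

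Let $F$ be a smooth, compactly supported function of finitely many modes, with $|F|\le1$. For large $N$, put $F^N_t=F\circ S^N_t\circ\Pi_N$. Then
\[
 \partial_tF^N_t=\Lcal_NF^N_t=\Lcal_0F_t^N-DF^N_t[\mathfrak e_N].
\]
Let $I(t)=\int\zeta\chi_{N,R}F_t^N\,\dd\nu$. Applying \eqref{eq:annihilator} to $\chi_{N,R}F^N_t$, we obtain
\[
 I'(t)-I(t)=-\int\zeta F_t^N\Lcal_0\chi_{N,R}\,\dd\nu-\int\zeta\chi_{N,R}\,DF_t^N[\mathfrak e_N]\,\dd\nu.
\]
Take $\delta=R^{-2/\eta}$ and $0\le t\le\delta$. By \eqref{eq:cutoff}, the first term is at most $C\delta^2$, with $C$ independent of $F$ and $N$. On the support of $\chi_{N,R}$, formula \eqref{eq:gauge} and Lemma~\ref{lem:linearized} give
\[
 |DF_t^N[\mathfrak e_N]|\le C_F\big(\|\mathfrak e_N\|_{H^{-\kappa}}+|D\rho_N[\mathfrak e_N]|\big).
\]
So the second term tends to zero as $N\to\infty$, uniformly in $t$, by Lemma~\ref{lem:error}.

Integrate in $t$, remove $\chi_{N,R}$ by \eqref{eq:cutoff}, and let $N\to\infty$. By \eqref{eq:Bourgain},
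\[
 \Big|\int\zeta\,(F\circ S_\delta-\ee^\delta F)\,\dd\nu\Big|\le C\delta^2.
\]
Taking the supremum over $F$ gives $\|\zeta\circ S_{-\delta}-\ee^\delta\zeta\|_{L^1(\nu)}\le C\delta^2$. Since $S_{-\delta}$ preserves $\nu$,
\[
 (\ee^\delta-1)\|\zeta\|_{L^1(\nu)}\le C\delta^2.
\]
Letting $R\to\infty$ shows that $\zeta=0$. Thus $\mathscr P$ is a core.

For the last assertion, the equation for $\varrho_t$ now extends to all test functions $F$ in the domain of $\Lcal$. Hence $r\mapsto\int\varrho_r\,\mathcal U(t-r)F\,\dd\nu$ is constant, which gives $\varrho_t=\varrho_0\circ S_{-t}$.
\end{proof}

\section{Time-dependent correlations of Wick observables}\label{sec:dynamics}

We now deduce Theorem~\ref{thm:main}(ii) from the four statements of Subsection~\ref{subsec:outline}. Let $\mathscr W$ be the free unital $*$-algebra generated by symbols $u_p(t)$, with $p\in\mathbb Z^2$ and $t\in\mathbb R$. The substitution $u_p(t)\mapsto\UU_\lambda(t)b_p$ makes $\omega_\lambda$ a state on $\mathscr W$. It is invariant under the time shifts $U(t)$ of $\mathscr W$.

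\subsection{Uniform bounds and compactness}

The following argument is the one used for chessboard estimates \cite{FILS78}.

\begin{lemma}\label{lem:chessboard}
For a word $W$ with fixed momenta, $|\omega_\lambda(W)|\le C$ uniformly in the times and in small $\lambda$.
\end{lemma}

\begin{proof}
It suffices to treat words of length $n=2^k$ in a finite alphabet consisting of $1$ and of real and imaginary parts of generators. Let $\mathfrak M\ge1$ be the maximum of $|\omega_\lambda(W)|$ over these words.

Suppose that $|\omega_\lambda(W)|\ge\mathfrak M-o(1)$ and that $W$ contains a block $x^l$, where $x$ is a letter and $l\le n/2$. By (T), we may rotate $W$ into $W_1W_2$, where both factors have length $n/2$ and $W_2$ begins with $x^l$. The Cauchy--Schwarz inequality gives
\[
 (\mathfrak M-o(1))^2\le\omega_\lambda(W_1W_1^*)\,\omega_\lambda(W_2^*W_2)\le\mathfrak M\,\omega_\lambda(W_2^*W_2).
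\]
So $\omega_\lambda(W_2^*W_2)\ge\mathfrak M-o(1)$, and this word contains $x^{2l}$. Starting from a maximizer, after $k$ steps we obtain $\mathfrak M\le\omega_\lambda(x^n)+o(1)$. The right side involves a single time, and is bounded by (E).
\end{proof}

By (T), the Cauchy--Schwarz inequality, Lemma~\ref{lem:chessboard}, and (G) with $Q=0$, changing one time in a word by $t$ changes its expectation by at most $C|t|+o(1)$. Every sequence $\lambda_n\downarrow0$ therefore has a subsequence along which all word expectations converge, locally uniformly in the times, to continuous limits. These define a shift-invariant state $\omega$ on $\mathscr W$, which is a trace by (T). It suffices to identify $\omega$.

\subsection{Identification of the limit}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(ii)}]
Let $\mathcal K$ be the Hilbert space obtained from $\mathscr W$ and $\langle W,W'\rangle=\omega(W^*W')$. The shifts $U(t)$ form a strongly continuous unitary group on $\mathcal K$; call its generator $\mathbb L$. Generators at equal times commute in the limit, because their commutators are $0$ or $\pm\lambda$. By (E), the words at time zero span a copy of $\mathscr P$ with the inner product of $L^2(\nu)$. We thus regard $L^2(\nu)$ as a closed subspace of $\mathcal K$. For $W\in\mathscr W$, $Q\in\mathscr P$, and $F\in L^4(\nu)$,
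\begin{equation}\label{eq:module}
 \langle(WQ)^*,F\rangle=\langle(QW)^*,F\rangle=\langle W^*,QF\rangle.
\end{equation}
This is traciality when $F\in\mathscr P$, and the general case follows by approximation in $L^4(\nu)$.

\emph{The generator.} We claim that $\mathbb LP=\Lcal_0P$ for every $P\in\mathscr P$. Passing to the limit in (G), and letting $Q\to\Lcal_0u_p$, proves this for $P=u_p$. It also holds for $\bar u_p$, since the adjoint is an isometry of $\mathcal K$ that commutes with $U(t)$. Suppose that it holds for $P$ and $P'$. For $W\in\mathscr W$,
\[
 \Big\langle W^*,\frac{U(t)(PP')-PP'}t\Big\rangle
 =\Big\langle\big(W\,U(t)P\big)^*,\frac{U(t)P'-P'}t\Big\rangle+\Big\langle(P'W)^*,\frac{U(t)P-P}t\Big\rangle.
\]
Words depend continuously on their times in $\mathcal K$. By \eqref{eq:module}, the right side therefore tends to $\langle W^*,\Lcal_0(PP')\rangle$ as $t\to0$. Since $\mathscr W$ is dense and shift invariant, this integrates to
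\[
 U(t)(PP')-PP'=\int_0^tU(r)\Lcal_0(PP')\,\dd r,
\]
and the claim follows by induction on the degree.

\emph{One observable.} By (U), the closed operator $\mathbb L$ extends $\Lcal$. For $F$ in the domain of $\Lcal$, the function $r\mapsto U(t-r)\mathcal U(r)F$ is then constant. Hence $U(t)F=F\circ S_t$ for all $F\in L^2(\nu)$.

\emph{Products.} Suppose that $W,W'\in\mathscr W$ are equal in $\mathcal K$ to functions $F,F'\in L^4(\nu)$. Let $Q\in\mathscr P$ tend to $F$ in $L^4(\nu)$. For every $Y\in\mathscr W$, traciality and \eqref{eq:module} give
\[
 \langle Y^*,WW'\rangle=\langle(W'Y)^*,F\rangle=\lim_Q\omega(YQW')=\lim_Q\langle Y^*,QF'\rangle=\langle Y^*,FF'\rangle.
\]
So $WW'=FF'$ in $\mathcal K$. Each $P_j\circ S_{t_j}$ lies in every $L^r(\nu)$, $r<\infty$. By induction,
\[
 \prod_{j=1}^JU(t_j)P_j=\prod_{j=1}^JP_j\circ S_{t_j}\qquad\text{in }\mathcal K.
\]
Taking the inner product with $1$ identifies the limit. It does not depend on the subsequence, and the theorem follows.
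\end{proof}

\appendix

\section{Proof of Proposition~\ref{prop:random}}\label{app}

The estimates here are essentially those of Bourgain \cite{B96}, and we organize them with random tensors as in \cite{OW25}. We include the proof because the decay in $M$ is needed in \eqref{eq:cutoff}.

We use the following result of Deng--Nahmod--Yue \cite[Proposition~4.14]{DNY22}; see also \cite[Section~2.3]{OW25}. Let $\xi_k$ be independent standard complex Gaussians, with $\xi_k^+=\xi_k$ and $\xi_k^-=\bar\xi_k$. Let $\mathsf h$ be a tensor with three groups of indices $I,O,A$, each index ranging over a square of side $CM$ in $\mathbb Z^2$. Assign signs $\iota_a$ to the indices in $A$, and assume that $\mathsf h$ vanishes when two of them with opposite signs coincide. Then, for $\epsilon>0$ and $r<\infty$,
\begin{equation}\label{eq:tensor}
 \Big\|\,\Big\|\sum_{k_A}\mathsf h\prod_{a\in A}\xi_{k_a}^{\iota_a}\Big\|_{I\to O}\Big\|_{L^r}
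 \le C_{r,\epsilon}M^\epsilon\max_{A=A_1\sqcup A_2}\|\mathsf h\|_{I\cup A_1\to O\cup A_2}.
\end{equation}
The arrows denote operator norms between the corresponding $\ell^2$ spaces. When $I$ is empty, this is the Wiener chaos estimate.

\subsection{Reduction to tensors}

Hypercontractivity gives $\|\rho_M-\rho_{M/2}\|_{L^r}\le C_r/M$. The difference $\mathcal T(z_M+y)-\mathcal T(z_{M/2}+y)$ is a sum of $O(\log^2(2M))$ trilinear terms. Each input is either $y$ or a random piece $z_L-z_{L/2}$ with $L\le M$, and at least one random piece has $L=M$. We bound these terms in $L^r(\mu_0)$, with the supremum over $y$ inside the norm. We may assume that $M$ is large.

The diagonal part of $\mathcal T$ is bounded in $X^{\kappa,0}$ by $CM^\kappa\sup_{M/2<|k|\le M}|u_k|$ times the $L^\infty_tL^2_x$ norms of the other two inputs. It contributes $O(M^{\kappa-1/2})$ and is discarded.

If two inputs equal $y$, decompose both into dyadic pieces of sizes $L,L'\le M$, where the piece labeled $M$ contains all frequencies above $M/2$. Say $L'\le L$. If $LL'\ge M^{9/8}$, then $L'\ge M^{1/8}$, and \eqref{eq:trilinear} gives the bound
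\[
 CM^\kappa(LL')^{\epsilon-\kappa}+CM^\epsilon(L')^{\epsilon-\kappa}\le CM^{2\epsilon-\kappa/8}.
\]
We may therefore assume that $LL'<M^{9/8}$, so that $L'\le M^{9/16}$.

In every remaining term, at most one input has frequencies above $M$, and it is deterministic. Split it into squares of side $M$. The corresponding outputs lie in squares of side $CM$ with bounded overlap. It suffices to treat each square, uniformly in its center, and the Sobolev weights cost a factor $CM^\kappa$.

For $n\in\mathbb Z$, let $\mathsf h^n$ be the indicator function of
\[
 k=k_1-k_2+k_3,\qquad k_2\ne k_1,k_3,\qquad|k|^2-|k_1|^2+|k_2|^2-|k_3|^2=n,
\]
restricted to the given frequency sets. Let $\mathsf H^n$ be the operator obtained by contracting $\mathsf h^n$ with the coefficients $u_{k_a}=h_{k_a}^{-1/2}\xi_{k_a}$ of the random inputs. It maps the deterministic indices $I$ to the output index $k$. For a given square, at most $CM^6$ values of $n$ occur.

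Since $\beta>1/2$, each deterministic input is a superposition $\int\ee^{\ii\tau t}\ee^{-\ii th}\phi_\tau\,\dd\tau$, where $\int\|\phi_\tau\|\,\dd\tau$ is controlled by its $X^{0,\beta}$ norm. For inputs that are modulated free waves of norm one, the time cutoff in the random factor bounds the $X^{0,-\beta'}$ norm of the output by
\begin{equation}\label{eq:levels}
 C\sup_\tau\Big(\sum_n\langle\tau+n\rangle^{-2\beta'}\|\mathsf H^n\|^2\Big)^{1/2}\le CM^{12\eta}\sup_n\|\mathsf H^n\|.
\end{equation}

The supremum over $n$ and over all centers $c$ involves only $M^C$ different random variables; compare \cite[Proposition~4.15]{DNY22}. Indeed, suppose that $|c|\ge CM$, and translate the two large frequencies to the origin. The quadratic constraint becomes $c\cdot\ell+q=n'$, where $(\ell,q)\in\mathbb Z^3$ is a function of the translated indices of size $O(M^2)$. The other constraints do not involve $c$. The intersection of a finite subset of $\mathbb R^3$ with a plane is determined by at most three of its points, which proves the assertion. Taking $r$ large in \eqref{eq:tensor}, we see that the supremum costs only $M^\epsilon$.

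\subsection{Counting}

Fix two of the four indices in the support of $\mathsf h^n$. Each of the other two determines the last one, and lies on a circle or, thanks to $k_2\ne k_1,k_3$, on a line. A line or a circle has $O(L)$ lattice points in a square of side $L$. Schur's test now gives the following bounds on the squared norm of $\mathsf h^n$.

If one side of a partition has three indices, the bound is $CL_aL_b^2$, for the sizes $L_a,L_b$ of any two of them. If each side has two indices, it is $CL_aL_b$, with one size chosen from each side. Finally, the squared $\ell^2$ norm is at most $CL_aL_b^2L_c^2$, for any three indices. We apply \eqref{eq:tensor} in three cases, omitting factors $M^\epsilon$.

\emph{Three random inputs, of sizes $M,L,L'$.} The $\ell^2$ bound gives
\[
 (ML^2L'^2)^{1/2}(MLL')^{-1}=M^{-1/2}.
\]

\emph{Two random inputs, of sizes $M,L$.} In every partition the random indices are either on opposite sides, or together on a side with three indices. The bound is
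\[
 (ML^2)^{1/2}(ML)^{-1}=M^{-1/2}.
\]

\emph{One random input.} Here $L'\le L$ and $LL'<M^{9/8}$. The two partitions give
\[
 (LL'^2+ML')^{1/2}M^{-1}\le CM^{27/32-1}=CM^{-5/32}.
\]

Including the Sobolev weights and \eqref{eq:levels}, these terms contribute at most $C_rM^{\kappa+12\eta+2\epsilon-5/32}$. Since $\kappa=1/10<5/32$, all exponents are negative if we choose first $\epsilon$ and then $\eta$ small. The logarithmically many terms can be summed, and Proposition~\ref{prop:random} follows. \qed

\begin{thebibliography}{FKSS25}

\bibitem[A98]{A98} S. Aida, Uniform positivity improving property, Sobolev inequalities, and spectral gaps, \emph{J. Funct. Anal.} 158 (1998).

\bibitem[AF02]{AF02} S. Albeverio and B. Ferrario, Uniqueness results for the generators of the two-dimensional Euler and Navier--Stokes flows. The case of Gaussian invariant measures, \emph{J. Funct. Anal.} 193 (2002).

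\bibitem[AS23]{AS23} Z. Ammari and V. Sohinger, Gibbs measures as unique KMS equilibrium states of nonlinear Hamiltonian PDEs, \emph{Rev. Mat. Iberoam.} 39 (2023).

\bibitem[B93]{B93} J. Bourgain, Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations I, \emph{Geom. Funct. Anal.} 3 (1993).

\bibitem[B96]{B96} J. Bourgain, Invariant measures for the 2D-defocusing nonlinear Schr\"odinger equation, \emph{Comm. Math. Phys.} 176 (1996).

\bibitem[CKRT26]{CKRT26} C. Caraci, A. Knowles, A. Ranallo, and P. Torres Giesteira, The Euclidean $\phi^4_2$ theory as a limit of an inhomogeneous Bose gas, arXiv:2603.12241.

\bibitem[DNY22]{DNY22} Y. Deng, A. R. Nahmod, and H. Yue, Random tensors, propagation of randomness, and nonlinear dispersive equations, \emph{Invent. Math.} 228 (2022).

\bibitem[DMS20]{DMS20} A. Deuchert, S. Mayer, and R. Seiringer, The free energy of the two-dimensional dilute Bose gas. I. Lower bound, \emph{Forum Math. Sigma} 8 (2020).

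\bibitem[DLS78]{DLS78} F. J. Dyson, E. H. Lieb, and B. Simon, Phase transitions in quantum spin systems with isotropic and nonisotropic interactions, \emph{J. Stat. Phys.} 18 (1978).

\bibitem[FH88]{FH88} D. S. Fisher and P. C. Hohenberg, Dilute Bose gas in two dimensions, \emph{Phys. Rev. B} 37 (1988).

\bibitem[FILS78]{FILS78} J. Fr\"ohlich, R. Israel, E. H. Lieb, and B. Simon, Phase transitions and reflection positivity I, \emph{Comm. Math. Phys.} 62 (1978).

\bibitem[FKSS19]{FKSS19} J. Fr\"ohlich, A. Knowles, B. Schlein, and V. Sohinger, A microscopic derivation of time-dependent correlation functions of the 1D cubic nonlinear Schr\"odinger equation, \emph{Adv. Math.} 353 (2019).

\bibitem[FKSS22]{FKSS22} J. Fr\"ohlich, A. Knowles, B. Schlein, and V. Sohinger, The mean-field limit of quantum Bose gases at positive temperature, \emph{J. Amer. Math. Soc.} 35 (2022).

\bibitem[FKSS25]{FKSS25} J. Fr\"ohlich, A. Knowles, B. Schlein, and V. Sohinger, The Euclidean $\phi^4_2$ theory as a limit of an interacting Bose gas, \emph{J. Eur. Math. Soc.} 27 (2025).

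\bibitem[G71]{G71} J. Ginibre, Some applications of functional integration in statistical mechanics, in \emph{Statistical Mechanics and Quantum Field Theory} (Les Houches 1970), Gordon and Breach, 1971.

\bibitem[G75]{G75} L. Gross, Logarithmic Sobolev inequalities, \emph{Amer. J. Math.} 97 (1975).

\bibitem[G20]{G20} F. Grotto, Essential self-adjointness of Liouville operator for 2D Euler point vortices, \emph{J. Funct. Anal.} 279 (2020).

\bibitem[JLP19]{JLP19} M. Jeblick, N. Leopold, and P. Pickl, Derivation of the time dependent Gross--Pitaevskii equation in two dimensions, \emph{Comm. Math. Phys.} 372 (2019).

\bibitem[JR26]{JR26} L. Jougla and N. Rougerie, $\Phi^4_2$ theory limit of a many-body bosonic free energy, arXiv:2512.10704.

\bibitem[LNR15]{LNR15} M. Lewin, P. T. Nam, and N. Rougerie, Derivation of nonlinear Gibbs measures from many-body quantum mechanics, \emph{J. \'Ec. polytech. Math.} 2 (2015).

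\bibitem[LNR21]{LNR21} M. Lewin, P. T. Nam, and N. Rougerie, Classical field theory limit of many-body quantum Gibbs states in 2D and 3D, \emph{Invent. Math.} 224 (2021).

\bibitem[L26]{L26} H. Liang, An upper-symbol approach to $\Phi^4_d$ limits of Bose gases, arXiv:2609.26518.

\bibitem[LY01]{LY01} E. H. Lieb and J. Yngvason, The ground state energy of a dilute two-dimensional Bose gas, \emph{J. Stat. Phys.} 103 (2001).

\bibitem[MPP78]{MPP78} C. Marchioro, A. Pellegrinotti, and M. Pulvirenti, Selfadjointness of the Liouville operator for infinite classical systems, \emph{Comm. Math. Phys.} 58 (1978).

\bibitem[MS20]{MS20} S. Mayer and R. Seiringer, The free energy of the two-dimensional dilute Bose gas. II. Upper bound, \emph{J. Math. Phys.} 61 (2020).

\bibitem[NYZ26]{NYZ26} P. T. Nam, Z. Yang, and X. Zhu, $\mathcal P(\Phi)_2$ theory from many-body quantum Gibbs states, arXiv:2607.23084.

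\bibitem[NZZ25]{NZZ25} P. T. Nam, R. Zhu, and X. Zhu, $\Phi^4_3$ theory from many-body quantum Gibbs states, arXiv:2502.04884.

\bibitem[NZZ26]{NZZ26} P. T. Nam, R. Zhu, and X. Zhu, Dynamical classical-field limit of bosonic Gibbs states: Renormalized Hartree NLS correlations in 2D and 3D, arXiv:2608.26477.

\bibitem[OT18]{OT18} T. Oh and L. Thomann, A pedestrian approach to the invariant Gibbs measures for the 2-$d$ defocusing nonlinear Schr\"odinger equations, \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 6 (2018).

\bibitem[OW25]{OW25} T. Oh and Y. Wang, Revisiting Bourgain's probabilistic construction of solutions to the 2-$d$ cubic NLS, arXiv:2505.24271.

\bibitem[PRS01]{PRS01} N. Prokof'ev, O. Ruebenacker, and B. Svistunov, Critical point of a weakly interacting two-dimensional Bose gas, \emph{Phys. Rev. Lett.} 87 (2001).

\bibitem[PS02]{PS02} N. Prokof'ev and B. Svistunov, Two-dimensional weakly interacting Bose gas in the fluctuation region, \emph{Phys. Rev. A} 66 (2002).

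\bibitem[S74]{S74} B. Simon, \emph{The $P(\phi)_2$ Euclidean (Quantum) Field Theory}, Princeton University Press, 1974.

\end{thebibliography}

\end{document}
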